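\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\begin{document}

\title[Reaction-Diffusion Systems with Square Root White Noise]
{Stochastic Reaction-Diffusion Systems with Square Root White Noise in Dimensions Two and Three}
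\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove existence and uniqueness in law for competitive Lotka--Volterra systems in which every component is driven by space-time white noise with a square root coefficient. On the two-dimensional torus the reaction may contain all quadratic terms, the squares being renormalized. This constructs the continuum equation of directed percolation in two space dimensions. On $\R^2$ and $\R^3$ the reaction may contain all products of different components. This gives uniqueness in the Evans--Perkins martingale problem for competing species without any symmetry assumption.
\end{abstract}

\maketitle

\section{Introduction}

Populations that migrate, reproduce and compete are commonly modelled by reaction-diffusion systems. Births and deaths occur independently at different sites. Their fluctuations therefore add a noise which is white in space and time and whose variance is proportional to the density. For competition of Lotka--Volterra type one arrives at
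\begin{equation}\label{eq.rds}
\left\{\begin{aligned}
du_l &= \Big[\kappa_l\Delta u_l + a_lu_l - \sum_{m=1}^r c_{lm}u_lu_m\Big]dt + \sqrt{\gamma_lu_l}\,dW_l,\\
u_l(0)&=\xi_l,\qquad l=1,\ldots,r,
\end{aligned}\right.
\end{equation}
with independent space-time white noises $W_l$. For $r=1$ this is the Fisher--KPP equation with branching noise. Physicists know it as the Langevin equation of Reggeon field theory and use it to describe directed percolation near criticality \cite{CS,Ja}.\smallskip

In space dimension $d=1$ the solutions are functions. The scalar equation is the scaling limit of the long range contact process \cite{MT}, and uniqueness in law follows from Dawson's Girsanov theorem \cite{Da,EP1}. For white noise, pathwise uniqueness is known for coefficients which are H\"older continuous of order at least $3/4$ \cite{MP,LXY}, and it was recently shown to fail for the square root \cite{SBM}. Kunze \cite{Ku}, who was motivated by \cite{MT}, proved pathwise uniqueness and strong existence for systems with $\frac12$-H\"older coefficients in every dimension. In his theorem the noise is of trace class and the coupling between the components grows at most linearly. Our aim is to treat the white noise and the quadratic coupling of \eqref{eq.rds} in dimensions two and three.\smallskip

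For $d\geq 2$, already the equation without reaction is solved by a singular measure, namely super-Brownian motion \cite{DH}. Thus the products in \eqref{eq.rds} have to be given a meaning. For $l\neq m$, the product $u_lu_m$ can be read as a collision local time \cite{BEP}. With this interpretation, Evans and Perkins \cite{EP1} constructed solutions for two species in dimensions $2$ and $3$. They also showed that the interaction cannot be realized in higher dimensions, and that for $d=3$ the law of a solution is not absolutely continuous with respect to that of independent super-Brownian motions. Uniqueness was later proved for a different, historical martingale problem, which records the ancestry of all individuals \cite{EP2}, and for the original problem in the symmetric case \cite{My}. As far as we know, uniqueness in the original problem has otherwise remained open; see also \cite[Chapter IV]{Pe} and \cite{DMP}. The square $u_l^2$ is more singular, since its regularizations diverge. Renormalized self-intersection functionals of a given super-Brownian motion are studied in \cite{Ro}, but we know of no earlier solution theory in dimension $d\geq2$ for an equation with such a term in its drift.\medskip

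We prove that \eqref{eq.rds} has a global solution (Theorem \ref{t.ex}) which is unique in law (Theorem \ref{t.uniq}) in the following two situations.
\begin{enumerate}
\item The domain is the torus $\T^2$, the coefficients $c_{lm}\geq 0$ are arbitrary, and $u_l^2$ is the limit of $u_l\,(e^{\eps\Delta}u_l-C_\eps)$ with $C_\eps=\frac{\gamma_l}{8\pi\kappa_l}\log\frac1\eps+O(1)$.
\item The domain is $\R^2$ or $\R^3$, the coefficients $c_{lm}\geq 0$ are arbitrary for $l\neq m$, and $c_{ll}=0$.
\end{enumerate}
The number of species, the diffusivities and the branching rates are unrestricted. The initial data are bounded functions with compact support. We also show that the regularized equations converge, and that at each fixed time the convergence holds in total variation. At a fixed time, the law of the solution is absolutely continuous with respect to that of independent super-Brownian motions, in contrast to the result on path space quoted above. Our method does not cover the square $u_l^2$ for $d=3$.\medskip

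The idea of the proof is as follows. We regard the reaction as a perturbation of the semigroup $\cP_s$ of independent super-Brownian motions. For a bounded measurable function $F$, the derivative of $\cP_sF$ in the direction of a general measure is of order $1/s$, which just fails to be integrable. We split the reaction term into contributions from dyadic scales $\eps$. Each of them has a density with respect to the current state, and in such a direction the derivative is only of order $s^{-1/2}$. This is useful if $\eps$ is not too small compared with $s$. If $\eps\ll s$, the contribution oscillates rapidly and is small after smoothing. For $d\leq3$ the two ranges overlap. The resulting singularity in $s$ is integrable, and the Kolmogorov equation can be solved in the space of bounded measurable functions. Neither duality nor a genealogical description of the interacting system is needed.

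Several ingredients are borrowed. The perturbative approach to martingale problems is that of Stroock and Varadhan \cite{SV}. For finite-dimensional square root diffusions it was combined with Poisson cluster decompositions in \cite{ABBP,BP}. Domination by super-Brownian motions and the use of It\^o's formula for collisions come from \cite{BEP}. Treating the drift as a smoother remainder in the renormalized square follows Da Prato and Debussche \cite{DD}. Our global bound uses a solution-dependent cutoff scale with logarithmic cost, as in \cite{HR}. For Gaussian singular equations, absolute continuity of fixed-time laws is the theme of \cite{MRS}.\smallskip

Section \ref{s.prelim} states the hypotheses, defines solutions and proves the two derivative bounds. Section \ref{s.apriori} estimates the reaction term along an arbitrary solution. Uniqueness and existence are the subjects of Sections \ref{s.uniq} and \ref{s.ex}. Section \ref{s.examples} specializes the results to the two classical models.

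\section{Preliminaries}\label{s.prelim}

We work on a fixed but arbitrary time interval $[0,T]$. Filtrations satisfy the usual conditions. The constants $C,c>0$ and those hidden in $\lesssim$ are deterministic and depend only on $T$, the domain, the coefficients and $\xi$. We put
\[
\eps_n:=2^{-n},\qquad \alpha:=\tfrac1{10},\qquad \delta:=10^{-3},\qquad \mu:=\tfrac d2-1+\delta .
\]

\subsection{The differential operators}
Our first hypothesis is
\begin{itemize}
\item[(A)] Either $\OO=\T^2$ and $d=2$, or $\OO=\R^d$ with $d\in\{2,3\}$. The constants $\kappa_l$ are positive. The initial data $\xi_l$ are nonnegative, bounded, measurable functions with compact support.
\end{itemize}
Let $P_t=e^{t\Delta}$, let $p_t$ be its kernel and put $S_l(t):=P_{\kappa_lt}$. We write $\|\cdot\|_q$ for the norm of $L^q(\OO)$, and also use $\|\cdot\|_1$ for the total variation of a measure. On bounded time intervals, $\|P_tf\|_2\lesssim t^{-d/4}\|f\|_1$ and $|\partial_tp_t|\lesssim t^{-1}p_{2t}$. On $\T^2$ we denote the norm of $H^{-1/2}$ by $\|\cdot\|_-$. Fourier expansion gives
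\begin{equation}\label{eq.sob}
\begin{gathered}
\|f\|_-^2\eqsim\int_0^1\tau^{-1/2}\|P_\tau f\|_2^2\,d\tau,\\
\|P_tf\|_2\lesssim t^{-1/4}\|f\|_-,\qquad \|P_tf\|_\infty\lesssim t^{-3/4}\|f\|_- .
\end{gathered}
\end{equation}
The state space $E$ consists of the $r$-tuples of finite nonnegative measures on $\OO$, with the weak topology. For $u\in E$ let
\[
[u]:=1+\max_l\Big(\|u_l\|_1+\sup_{0<\tau\leq1}\tau^\mu\|P_\tau u_l\|_\infty\Big).
\]
On $\T^2$, \eqref{eq.sob} shows that $\|hu_l\|_-\lesssim\|h\|_\infty[u]$ for bounded functions $h$.

\subsection{The reaction term}
We assume
\begin{itemize}
\item[(F)] $a_l\in\R$ and $c_{lm}\geq0$. If $\OO=\R^d$, then $c_{ll}=0$ for all $l$.
\end{itemize}
Only pairs $(l,m)$ with $c_{lm}\neq0$ are considered below, so the case $l=m$ occurs only on the torus. For $n\geq0$ and $u\in E$ define the signed measures
\[
b^n_{lm}(u):=\big(P_{\eps_n}u_m-\one_{l=m}C_{l,n}\big)u_l,\qquad
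f^n_l(u):=a_lu_l-\sum_m c_{lm}b^n_{lm}(u),
\]
where, on $\T^2$,
\[
C_{l,n}:=\frac{\gamma_l}{2\kappa_l}\int_{\eps_n}^1p_v(0)\,dv=\frac{\gamma_l}{8\pi\kappa_l}\log\frac1{\eps_n}+O(1).
\]
For $n\geq1$, the contribution of the scale $\eps_n$ is
\[
\nu^n_{lm}(u):=b^n_{lm}(u)-b^{n-1}_{lm}(u)=g^n_{lm}u_l,
\]
with $g^n_{lm}:=(P_{\eps_n}-P_{2\eps_n})u_m-\one_{l=m}(C_{l,n}-C_{l,n-1})$.

For $t\in(0,T]$, let $N(t,u)$ be the smallest $K\in[1,\infty]$ such that $\|u_l\|_1\leq K$ for all $l$ and
\begin{equation}\label{eq.N}
\la u_l,(g^n_{lm})^2\ra^{1/2}\leq K\eps_n^{-1/4-\delta},\qquad
\|P_\tau\nu^n_{lm}(u)\|_1\leq K\eps_n^{\alpha-5\delta}\tau^{-\alpha}
\end{equation}
for all pairs $(l,m)$, all $n\geq1$ and all $0<\tau\leq t\wedge1$. The function $N$ is lower semicontinuous. For a path $u(\cdot)$ we write $N^*(u):=\sup_{0<t\leq T}N(t,u(t))$.

Since $\|P_\tau\nu\|_1$ decreases in $\tau$ and $\varphi=P_1\varphi-\int_0^1P_\tau\Delta\varphi\,d\tau$, we have
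\begin{equation}\label{eq.cauchy}
|\la\nu^n_{lm}(u),\varphi\ra|\lesssim N(t,u)\,t^{-\alpha}\eps_n^{\alpha-5\delta}\big(\|\varphi\|_\infty+\|\Delta\varphi\|_\infty\big).
\end{equation}
Hence, if $N(t,u)<\infty$, the limits $b^\infty_{lm}(u)$ and $f_l^\infty(u)$ exist as functionals on $C^2_b(\OO)$.

\subsection{The noise term}
The last hypothesis is
\begin{itemize}
\item[(G)] The noises $W_l$ are independent and $\gamma_l>0$.
\end{itemize}
It enters through a martingale problem. We say that a continuous, adapted, $E$-valued process $u$ \emph{has drift} $B=(B_1,\ldots,B_r)$ if, for $\varphi\in C_b^\infty(\OO)$, the processes
\begin{equation}\label{eq.mp}
M_l(t,\varphi):=\la u_l(t)-u_l(0),\varphi\ra-\int_0^t\la u_l(s),\kappa_l\Delta\varphi\ra\,ds-\int_0^t\la B_l(s),\varphi\ra\,ds
\end{equation}
are continuous local martingales with
\begin{equation}\label{eq.qv}
\big\la M_l(\cdot,\varphi),M_m(\cdot,\psi)\big\ra_t=\one_{l=m}\gamma_l\int_0^t\la u_l(s),\varphi\psi\ra\,ds .
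\end{equation}
As usual, the $M_l$ extend to orthogonal martingale measures, and \eqref{eq.mp} extends to smooth time-dependent test functions \cite[Section II.5]{Pe}. For $B=0$, the components are independent super-Brownian motions. We call this the \emph{free process} and denote its semigroup by $\cP_s$.

We use Dawson's Girsanov theorem \cite{Da}, \cite[Section IV.1]{Pe} in the following form. Let $h_l(t,u,x)$ be Borel functions which are bounded from above, and bounded on sets where the total mass of $u$ is bounded. Then, from any initial time and state, there is a process with drift $B_l(t)=h_l(t,u(t),\cdot)u_l(t)$. Its law up to time $T$ is unique and equivalent to that of the free process. In particular there is a process $u^n$ with $u^n(0)=\xi$ and drift $f^n(u^n)$, which we call the \emph{$n$-th approximation}.\smallskip

If $F(u)=\exp(-\sum_l\la u_l,\varphi_l\ra)$ with $0\leq\varphi_l\in C_b^\infty$, then
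\begin{equation}\label{eq.laplace}
\cP_sF(u)=\exp\Big(-\sum_l\la u_l,V_l(s)\ra\Big),\qquad \partial_sV_l=\kappa_l\Delta V_l-\frac{\gamma_l}2V_l^2,\quad V_l(0)=\varphi_l .
\end{equation}
The cluster decomposition \cite[Section II.7]{Pe} provides probability kernels $R^l_s(x,dw)$ on the finite measures such that
\[
V_l(s,x)=\frac{2}{\gamma_ls}\int\big(1-e^{-\la w,\varphi_l\ra}\big)R^l_s(x,dw).
\]
Thus $\cP_sF(u)=\E F(Z)$, where the $Z_l=\sum_iw_i$ are independent and $(x_i,w_i)$ is a Poisson process with intensity $\frac2{\gamma_ls}u_l(dx)R^l_s(x,dw)$. For every bounded Borel function $F$ on $E$ we define
\[
D_l\cP_sF(u)(x):=\frac2{\gamma_ls}\int\E\big[F(Z+we_l)-F(Z)\big]R^l_s(x,dw),
\]
where $we_l$ has $w$ in position $l$ and zeros elsewhere. For $F$ as in \eqref{eq.laplace} this equals $-V_l(s,x)\cP_sF(u)$, the derivative with respect to $u_l$.

\begin{lem}\label{l.grad}
Let $F$ and $g$ be bounded Borel functions on $E$ and $\OO$, respectively, and let $\nu$ be a finite signed measure. Then
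\begin{align}
|\la gu_l,D_l\cP_sF(u)\ra|&\lesssim\|F\|_\infty\,s^{-1/2}\la u_l,g^2\ra^{1/2},\label{eq.grad1}\\
|\la\nu,D_l\cP_sF(u)\ra|&\lesssim\|F\|_\infty\,s^{-2}\int_0^s\|S_l(\tau)\nu\|_1\,d\tau.\label{eq.grad2}
\end{align}
\end{lem}

\begin{proof}
We omit the index $l$. By the Mecke formula,
\[
\la gu,D\cP_sF(u)\ra=\E\Big[F(Z)\Big(\sum_ig(x_i)-\frac2{\gamma s}\la u,g\ra\Big)\Big].
\]
The inner bracket is centered with variance $\frac2{\gamma s}\la u,g^2\ra$. This proves \eqref{eq.grad1}.

The Laplace functional of $R_s(x,\cdot)$ is $\Lambda_s(x)=1-\frac{\gamma s}2V(s,x)$. By \eqref{eq.laplace}, $\partial_s(s\Lambda_s)=\kappa\Delta(s\Lambda_s)+\Lambda_s^2$, whence $\Lambda_s=s^{-1}\int_0^sS(\tau)\Lambda_{s-\tau}^2\,d\tau$. Laplace functionals determine laws, so
\[
R_s(x,\cdot)=\frac1s\int_0^s\int_\OO p_{\kappa\tau}(x-y)\,R_{s-\tau}(y,\cdot)^{*2}\,dy\,d\tau .
\]
Therefore $D\cP_sF(u)=s^{-2}\int_0^sS(\tau)h_\tau\,d\tau$ with $\|h_\tau\|_\infty\leq4\|F\|_\infty/\gamma$, which proves \eqref{eq.grad2}.
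\end{proof}

The next lemma lets us argue pathwise. We call a random variable $\Xi\geq1$ \emph{tame} if each of its moments is bounded by a constant that does not depend on the process under consideration.

\begin{lem}\label{l.mart}
Fix $A\geq1$. For each level $n\geq0$, let at most $A2^{An}$ continuous, Hilbert space valued local martingales $J$ with $J(0)=0$ be given, together with numbers $a_J>0$. There is a tame $\Xi$ such that, almost surely, for all $n$, all $J$ of level $n$, all $t$ and all $K\geq1$,
\[
\la J\ra_t\leq Ka_J\quad\Longrightarrow\quad\|J(t)\|\leq\Xi\,\eps_n^{-\delta/2}K^{2/3}a_J^{1/2}.
\]
\end{lem}

\begin{proof}
Put $\zeta_J:=\sup_t\|J(t)\|a_J^{-1/2}(1+\la J\ra_t/a_J)^{-2/3}$. Stop $J$ when $\la J\ra$ reaches $2^ka_J$ and apply the Burkholder--Davis--Gundy inequality. This gives $\|\zeta_J\|_{L^p(\Omega)}\leq C_p\sum_{k\geq0}2^{k/2-2k/3}$. Now take $\Xi:=1+2\sup_n\eps_n^{\delta/2}\max_J\zeta_J$. For $p>2A/\delta$, its $p$-th moment is estimated by replacing the supremum and the maximum by sums.
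\end{proof}

\subsection{Solution concepts}

\begin{defn}\label{d.sol}
A \emph{solution} of \eqref{eq.rds} is a continuous, adapted, $E$-valued process $u$ on some filtered probability space, with $u(0)=\xi$, which has the following properties.
\begin{enumerate}
\item For all pairs $(l,m)$, all $t\leq T$ and all $\varphi\in C_b^\infty$, the limit
\[
\la L_{lm}(t),\varphi\ra=\lim_{n\to\infty}\int_0^t\la b^n_{lm}(u(s)),\varphi\ra\,ds
\]
exists in probability. If $\OO=\R^d$, then $L_{lm}$ is a continuous process of finite measures. If $\OO=\T^2$, then $L_{lm}$ is almost surely the primitive of an element of $L^8(0,T;H^{-1/2})$.
\item The martingale problem \eqref{eq.mp}, \eqref{eq.qv} holds with $\int_0^tB_l\,ds$ replaced by $\int_0^ta_lu_l\,ds-\sum_mc_{lm}L_{lm}(t)$.
\end{enumerate}
\end{defn}

On $\R^d$ this is the concept of \cite{EP1}, see Section \ref{s.examples}. On $\T^2$ the renormalized square has no sign, and the Sobolev condition takes the place of the requirement that $L_{lm}$ be a measure. No rate of convergence is assumed in (1).

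\section{A priori estimates}\label{s.apriori}

The goal of this section is to show that $N^*(u)<\infty$ almost surely for every solution. Hypotheses (A), (F) and (G) are in force and all processes start in $\xi$.

\begin{lem}\label{l.morrey}
\textup{(a)} Let $\OO=\T^2$ and let $u$ have drift $B$. There is a tame $\Xi$ such that the following holds almost surely. Whenever $B_l=h_lu_l+R_l$ on $[0,t]$ for all $l$, where $h_l(s,x)\leq\lambda(s)$ for a nonnegative function $\lambda$, we have
\[
\sup_{s\leq t}\,[u(s)]\lesssim\big(\Xi^3+\|R\|_{L^8(0,t;H^{-1/2})}\big)\exp\Big(C\int_0^t\lambda(s)\,ds\Big).
\]
\textup{(b)} The free process $X$ on $\R^d$ satisfies $\sup_{t\leq T}[X(t)]<\infty$ almost surely.
\end{lem}

\begin{proof}
(a) The martingales of level $n$ are
\[
J(t):=\int_0^{t\wedge\bar t}\int_\OO p_{2\eps_n+\kappa_l(\bar t-s)}(x-y)\,M_l(ds,dy),
\]
where $\bar t\leq T+1$ is a multiple of $\eps_n$ and $x$ runs through a grid of mesh comparable to $\sqrt{\eps_n}$. We apply Lemma \ref{l.mart} with $a_J=\eps_n^{\delta-2\mu}$. Fix $\tau_0>0$ and consider the finite quantity
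\[
y(t):=1+\max_l\,\sup_{s\leq t}\,\sup_{\tau_0\leq\tau\leq1}\tau^\mu\|P_\tau u_l(s)\|_\infty .
\]
If $\eps_n\geq\tau_0$, then $\la J\ra_t\lesssim y(t)\int_0^\infty(\eps_n+\sigma)^{-d/2-\mu}d\sigma\lesssim y(t)a_J$. Consequently $|J(t)|\lesssim\Xi\,y(t)^{2/3}\eps_n^{-\mu}$.

Given $\tau\in[\tau_0,1]$, $t$ and $x'$, choose $n$ with $\eps_{n+1}<\tau\leq\eps_n$, a time $\bar t\in[t,t+\eps_n]$ and a grid point $x$ nearest to $x'$. Since $u_l\geq0$, a comparison of Gaussian kernels and \eqref{eq.mp} yield
\begin{align*}
P_\tau u_l(t)(x')&\lesssim P_{2\eps_n}S_l(\bar t-t)u_l(t)(x)\\
&=P_{2\eps_n}S_l(\bar t)\xi_l(x)+\int_0^tP_{2\eps_n}S_l(\bar t-s)B_l(s)(x)\,ds+J(t).
\end{align*}
We estimate $h_lu_l$ from above by $\lambda u_l$. For $R_l$ we use \eqref{eq.sob} and the fact that $\sigma^{-3/4}$ belongs to $L^{8/7}(0,T)$. The result is
\[
y(t)\lesssim1+\|R\|_{L^8(0,t;H^{-1/2})}+\Xi\,y(t)^{2/3}+\int_0^t\lambda(s)y(s)\,ds .
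\]
Gronwall's lemma and Young's inequality give the asserted bound for $y(t)$. Finally let $\tau_0\to0$, and note that $\|u_l\|_1\lesssim\|P_1u_l\|_\infty$ on the torus.

(b) Almost surely, the mass of $X$ is bounded on $[0,T]$ and its supports stay in a ball $B(0,j)$ for some integer $j$ \cite{DIP}. On this event $P_\tau X_l(t)$ attains its maximum in the closure of that ball. For each $j$, repeat the proof of (a) with $B=0$ and with a grid covering $B(0,j)$.
\end{proof}

We next derive a formula for the contribution of one scale. Fix a pair $(l,m)$, a level $n\geq1$ and a dyadic number $\tau\in[\eps_n,1]$. Abbreviate
\[
\rho:=\eps_n,\qquad Q:=P_\rho-P_{2\rho},\qquad\omega(\sigma):=\frac{\rho}{\rho+\sigma},
\]
and define
\begin{align*}
k(\sigma)&:=\one_{l=m}\frac{\gamma_l}{2\kappa_l}\int_\rho^{2\rho}p_{v+2\kappa_l\sigma}(0)\,dv,\\
\Pi_\sigma(u)&:=P_\tau\Big[S_l(\sigma)u_l\cdot\big(QS_m(\sigma)u_m-k(\sigma)\big)\Big].
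\end{align*}
Then $\Pi_0(u)=P_\tau\nu^n_{lm}(u)$. The heat kernel bounds give
\begin{equation}\label{eq.Q}
|Qp_{\kappa_m\sigma}|\lesssim\omega(\sigma)p_{C(\rho+\sigma)},\qquad k(\sigma)\lesssim\omega(\sigma).
\end{equation}
For $q=1,2$ we also have
\begin{equation}\label{eq.Pi}
\|\Pi_\sigma(\xi)\|_q\lesssim\omega(\sigma),\qquad\|\partial_\sigma\Pi_\sigma(u)\|_q\lesssim\rho^{-4}\big(1+\max_j\|u_j\|_1\big)^2 .
\end{equation}
For the second inequality, move the Laplacian acting on $S_l(\sigma)u_l$ onto the other factor and onto $P_\tau$. As $\tau\geq\rho$, this costs at most $\rho^{-1-3d/4}$.

Let $u$ have drift $B$. Given $t$, let $\bar t$ be the smallest multiple of $\rho^5$ exceeding $t$, and write $\sigma=\bar t-s$. By \eqref{eq.mp}, $d[S_l(\sigma)u_l(s)]=S_l(\sigma)(B_l\,ds+dM_l)$. It\^o's product rule and the stochastic Fubini theorem give
\begin{equation}\label{eq.ito}
\Pi_{\bar t-t}(u(t))=\Pi_{\bar t}(\xi)+\int_0^t\big(I_1(s)+I_2(s)\big)\,ds+J(t).
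\end{equation}
Here the drift contributes
\[
I_1=P_\tau\Big[S_l(\sigma)B_l\cdot\big(QS_m(\sigma)u_m-k(\sigma)\big)+S_l(\sigma)u_l\cdot QS_m(\sigma)B_m\Big].
\]
The term $I_2$ vanishes for $l\neq m$. For $l=m$ it is the sum of the It\^o correction and the term containing $k'(\sigma)=-\gamma_l\int p_{\kappa_l\sigma}\,Qp_{\kappa_l\sigma}$, that is,
\begin{equation}\label{eq.I2}
I_2=\gamma_l\,q_\sigma*P_\tau u_l,\qquad q_\sigma:=p_{\kappa_l\sigma}\Big(Qp_{\kappa_l\sigma}-\int_\OO p_{\kappa_l\sigma}\,Qp_{\kappa_l\sigma}\Big).
\end{equation}
The constants $C_{l,n}$ were chosen so that $q_\sigma$ has integral zero.

Finally, $J$ is an $L^2(\OO)$-valued local martingale. Its integrands with respect to $M_l(ds,dy)$ and $M_m(ds,dy)$ are
\[
P_\tau\big[p_{\kappa_l\sigma}(\cdot-y)(QS_m(\sigma)u_m-k(\sigma))\big]\quad\text{and}\quad P_\tau\big[S_l(\sigma)u_l\cdot Qp_{\kappa_m\sigma}(\cdot-y)\big].
\]
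From $\|P_\tau f\|_2\lesssim\tau^{-d/4}\|f\|_1$, \eqref{eq.Q} and $\int_0^\infty\omega^2=\rho$ we obtain
\begin{equation}\label{eq.J}
\la J\ra_t\lesssim\tau^{-d/2}\rho\sup_{s\leq t,\;v\geq\rho}\Big(\big\la u_l,(\one_{l=m}+P_vu_m)^2\big\ra+\big\la u_m,(P_vu_l)^2\big\ra\Big)(s).
\end{equation}
There are at most $C(n+1)2^{5n}$ choices of $(l,m,\tau,\bar t)$. Lemma \ref{l.mart} therefore provides a tame $\Xi$ such that, for all $K\geq 1$,
\begin{equation}\label{eq.Jbound}
\la J\ra_t\lesssim K^3\tau^{-d/2}\rho^{2-d/2-2\delta}\quad\Longrightarrow\quad\|J(t)\|_2\lesssim\Xi K^2\tau^{-d/4}\rho^{1-d/4-2\delta}.
\end{equation}

\begin{prop}\label{p.torus}
Let $\OO=\T^2$ and let $u$ have drift $B$. There is a tame $\Xi$ such that, almost surely, the following holds for all $t\in(0,T]$ and $K\geq1$. If $\sup_{s\leq t}[u(s)]\leq K$ and $\|B\|_{L^8(0,t;H^{-1/2})}\leq K$, then $N(t,u(t))\lesssim\Xi K^2$ and
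\begin{equation}\label{eq.numinus}
\|\nu^n_{lm}(u(t))\|_-\lesssim\Xi K^2\,t^{-\alpha}\eps_n^{\alpha-2\delta}\qquad(n\geq1).
\end{equation}
In particular, $N^*(u)<\infty$ almost surely for every solution $u$.
\end{prop}

\begin{proof}
Here $\mu=\delta$. We claim that
\begin{equation}\label{eq.claim}
\|P_\tau\nu^n_{lm}(u(t))\|_2\lesssim\Xi K^2(\rho/\tau)^{\alpha}\rho^{-2\delta}\qquad(0<\tau\leq t\wedge1).
\end{equation}
Since $\|g^n_{lm}\|_\infty\lesssim K\rho^{-\delta}$, the left-hand side is at most $CK^2\rho^{-\delta}\tau^{-\delta}$. This settles the case $\tau<\rho$. By monotonicity in $\tau$, it remains to consider dyadic $\tau\geq\rho$, for which we use \eqref{eq.ito}.

By \eqref{eq.Pi}, replacing $\Pi_{\bar t-t}$ by $\Pi_0$ costs at most $CK^2\rho$, and $\|\Pi_{\bar t}(\xi)\|_2\lesssim\rho/\tau$. By \eqref{eq.sob} and \eqref{eq.Q},
\[
\|I_1(s)\|_2\lesssim K\omega(\sigma)\sigma^{-1/4-\delta}\|B(s)\|_- ,
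\]
so H\"older's inequality gives $\int_0^t\|I_1\|_2\lesssim K^2\rho^{5/8-\delta}$. The kernel $q_\sigma$ in \eqref{eq.I2} has integral zero and satisfies $|q_\sigma|\lesssim\rho(\rho+\sigma)^{-2}p_{\kappa_l\sigma}$. As $\|\nabla P_\tau u_l\|_\infty\lesssim K\tau^{-1/2-\delta}$, we find
\[
\int_0^t\|I_2\|_2\,ds\lesssim K\tau^{-1/2-\delta}\int_0^\infty\frac{\rho\,\sigma^{1/2}}{(\rho+\sigma)^2}\,d\sigma\lesssim K(\rho/\tau)^{1/2}\rho^{-\delta}.
\]
The supremum in \eqref{eq.J} is at most $CK^3\rho^{-2\delta}$. Hence \eqref{eq.Jbound} yields $\|J(t)\|_2\lesssim\Xi K^2(\rho/\tau)^{1/2}\rho^{-2\delta}$. This proves \eqref{eq.claim}.

The bound for $N$ follows from \eqref{eq.claim} and the bound for $g^n_{lm}$. Inequality \eqref{eq.numinus} follows from \eqref{eq.claim} and \eqref{eq.sob}, because $2\alpha<\frac12$.

If $u$ is a solution, Lemma \ref{l.morrey} with $h_l=a_l$ shows that $\sup_t[u(t)]<\infty$. Then the whole drift lies in $L^8(0,T;H^{-1/2})$, and the first part applies.
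\end{proof}

For $d=3$ the $L^2$-bound \eqref{eq.Jbound} is too weak by itself. We combine it with the fact that collisions take place on a small set.

\begin{lem}\label{l.free}
Let $X$ be the free process on $\R^d$ and let $l\neq m$. Almost surely there is a finite $K$ with the following properties.
\begin{enumerate}
\item $[X(t)]\leq K$ and $\la X_l(t),P_vX_m(t)\ra\leq K$ for all $t\leq T$ and $v>0$.
\item Let $n\geq K$, $\rho=\eps_n$, let $\tau\in[\rho,1]$ be dyadic and $t\in[\tau,T]$. Let $\Sigma$ be the set of points which are within distance $R:=\tau^{1/2}\rho^{-\delta}$ of both $\operatorname{supp}X_l(t)$ and $\operatorname{supp}X_m(t)$. Then $|\Sigma|\leq K\tau^{d-2}\rho^{-2d\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{l.morrey}, $K_1:=\sup_t[X(t)]$ is finite. So is
\[
y_n:=1+\sup_{t\leq T,\;v\geq\eps_n}\la X_l(t),P_vX_m(t)\ra .
\]
We use \eqref{eq.ito} at the levels $j\leq n$, with $P_\tau$ replaced by integration over $\R^d$. Now $I_1=I_2=0$, and \eqref{eq.J} holds without the factor $\tau^{-d/2}$. Thus $\la J\ra_t\lesssim K_1y_n\eps_j^{1-\mu}$. The second bound in \eqref{eq.Pi} allows us to replace $\bar t$ by $t$ on both sides of \eqref{eq.ito}. With Lemma \ref{l.mart} we get
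\[
\big|\la\nu^j_{lm}(X(t)),1\ra-\la S_l(t)\xi_l,(P_{\eps_j}-P_{2\eps_j})S_m(t)\xi_m\ra\big|\lesssim K_1^2\eps_j+\Xi(K_1y_n)^{2/3}\eps_j^{1/5}.
\]
Sum over $j$. The terms containing $\xi$ telescope to a bounded quantity. Since $p_v\lesssim p_{v'}$ for $v\leq v'\leq2v$, we conclude that $y_n\lesssim K_1^2+\Xi(K_1y_n)^{2/3}$. Hence $\sup_ny_n<\infty$.

(2) Fix $K\geq1$, $n$, $\tau$ and a multiple $t_0$ of $\tau/2$. We condition on $X(t_0)$ and assume that it satisfies the bounds in (1). During the interval $[t_0+\tau/2,t_0+\tau]$, the process $X_l$ is the sum of those clusters issued at time $t_0$ which live for at least $\tau/2$. Their roots form a Poisson process $\cX_l$ of intensity $4X_l(t_0)/(\gamma_l\tau)$, independent of the corresponding process $\cX_m$.

By \cite[Theorem 3.3]{DIP}, a super-Brownian motion started from a unit point mass charges the complement of the concentric ball of radius $R\geq C\sqrt\tau$ before time $\tau$ with probability at most $C\tau^{-1}e^{-cR^2/\tau}$. For large $n$, therefore, all our clusters stay within distance $R$ of their roots, except with probability $CK\tau^{-1}\exp(-c\rho^{-2\delta})$.

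For a Poisson process $(x_i)$ of intensity $\pi$ and a bounded function $h\geq0$, the exponential Chebyshev inequality gives
\begin{equation}\label{eq.poisson}
\P\Big(\sum_ih(x_i)>2\la\pi,h\ra+\|h\|_\infty\rho^{-\delta}\Big)\leq\exp(-\rho^{-\delta}).
\end{equation}
Apply this to $\cX_l$ and $h(x):=X_m(t_0)(B(x,4R))$. By (1), $\la X_l(t_0),h\ra\lesssim KR^d$ and $\|h\|_\infty\lesssim K\min\{R^{2-2\delta},1\}\leq KR^{d-2}$. Outside the exceptional event we thus have $\sum_{x\in\cX_l}h(x)\lesssim KR^d/\tau$. Next condition on $\cX_l$, and apply \eqref{eq.poisson} to $\cX_m$ and the indicator of the $4R$-neighbourhood of $\cX_l$. Since $R^d\tau^{-2}\geq\rho^{-\delta}$, at most $CKR^d\tau^{-2}$ points of $\cX_m$ lie in this neighbourhood. The balls of radius $2R$ around these points cover $\Sigma$ for every $t\in[t_0+\tau/2,t_0+\tau]$. Hence $|\Sigma|\lesssim KR^{2d}\tau^{-2}=K\tau^{d-2}\rho^{-2d\delta}$.

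For each $n$ there are at most $C/\rho$ choices of $(\tau,t_0)$, so the exceptional probabilities are summable. The Borel--Cantelli lemma, applied for every integer $K$, proves (2) after enlarging $K$.
\end{proof}

We also need the domination theorem of \cite[Theorem 5.1]{BEP}, see also \cite[Section IV.1]{Pe}. Suppose that $u$ solves \eqref{eq.mp}, \eqref{eq.qv} with $\int_0^tB_l\,ds$ replaced by $\int_0^ta_lu_l\,ds-A_l(t)$, where the $A_l$ are continuous, nondecreasing, adapted, measure-valued processes starting at zero. Then, on an extension of the probability space, there is a process $X$ with $X(0)=u(0)$ and drift $(a_lX_l)_l$ such that $u_l\leq X_l$ for all $l$. It is obtained by letting the removed mass $A_l$ immigrate into an additional population with the parameters $\kappa_l,a_l,\gamma_l$. By the Girsanov theorem, Lemma \ref{l.free} holds for this $X$ as well.

\begin{prop}\label{p.space}
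Let $\OO=\R^d$. Then $N^*(u)<\infty$ almost surely for every solution $u$. Moreover, the laws of the random variables $N^*(u^j)$, $j\geq0$, are tight.
\end{prop}

\begin{proof}
Let $u$ be a solution or one of the approximations. Let $X$ dominate $u$, and let $K\geq1$ be as in Lemma \ref{l.free}. We take $K$ to be a function of $X$, so that its law does not depend on $u$. Then $[u(t)]\leq K$ and $\|b^n_{lm}(u(t))\|_1\leq K$ for all $n$ and $t$. For a solution it follows that $L_{lm}$ is Lipschitz continuous in total variation. So in either case $u$ has a drift $B$ with $\|B_l(s)\|_1\lesssim K$. Furthermore,
\begin{equation}\label{eq.sq}
\la u_l,(P_vu_m)^2\ra+\la u_m,(P_vu_l)^2\ra\lesssim K^2\rho^{-\mu}\qquad(v\geq\rho).
\end{equation}
This gives the first inequality in \eqref{eq.N}. If $\tau<\rho$ or $n<K$, the second follows from $\|\nu^n_{lm}\|_1\leq2K$, with a constant depending only on $K$.

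Let now $n\geq K$ and let $\tau\in[\rho,t\wedge1]$ be dyadic. If $x\notin\Sigma$, $y\in\operatorname{supp}u_l(t)$ and $y'\in\operatorname{supp}u_m(t)$, then $|x-y|>R/2$ or $|y-y'|>R/2$. Therefore
\[
\int_{\Sigma^c}|P_\tau\nu^n_{lm}(u(t))|\,dx\lesssim K^2\rho^{-d/2}\exp(-c\rho^{-2\delta})\lesssim K^2\rho .
\]
On $\Sigma$ we use \eqref{eq.ito}, where $I_2=0$. By \eqref{eq.Pi}, the initial term and the passage from $\Pi_{\bar t-t}$ to $\Pi_0$ contribute at most $CK^2\rho/\tau$ in $L^1$. By \eqref{eq.Q},
\[
\int_0^t\|I_1\|_1\,ds\lesssim K^2\int_0^\infty\omega(\sigma)\sigma^{-\mu}\,d\sigma\lesssim K^2\rho^{1/4}.
\]
Finally, \eqref{eq.J}, \eqref{eq.sq}, \eqref{eq.Jbound} and Lemma \ref{l.free} give
\[
\int_\Sigma|J(t)|\,dx\leq|\Sigma|^{1/2}\|J(t)\|_2\lesssim\Xi K^3(\rho/\tau)^{1-d/4}\rho^{-(d+2)\delta}.
\]
Altogether $\|P_\tau\nu^n_{lm}(u(t))\|_1\lesssim\Xi K^3(\rho/\tau)^{1/4}\rho^{-5\delta}$. Thus $N^*(u)$ is at most a tame variable times a function of $K$, and both assertions follow.
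\end{proof}

\section{Uniqueness in law}\label{s.uniq}

\begin{thm}\label{t.uniq}
Assume \textup{(A)}, \textup{(F)} and \textup{(G)}. Any two solutions of \eqref{eq.rds} have the same law on $C([0,T];E)$. Every solution $u$ is a Markov process, and for each $t$ the law of $u(t)$ is absolutely continuous with respect to the law at time $t$ of the free process started in $\xi$.
\end{thm}

\begin{proof}
For bounded Borel $F$ put
\[
\cB^n_sF(u):=\sum_l\la f^n_l(u),D_l\cP_sF(u)\ra,\qquad\Gamma(s,t):=s^{-7/8}(s\wedge t)^{-3/40}.
\]
Fix $K\geq1$ and let $\chi_t(u):=\one_{\{N(t,u)\leq K\}}$. Constants $C_K$ may depend on $K$.\medskip

\emph{Step 1: The perturbation has an integrable singularity.}
Let $s,t\in(0,T]$ and $N(t,u)\leq K$. Lemma \ref{l.grad} and \eqref{eq.N} give two estimates for the same quantity:
\[
|\la\nu^n_{lm}(u),D_l\cP_sF(u)\ra|\lesssim K\|F\|_\infty\min\Big\{s^{-1/2}\eps_n^{-1/4-\delta},\;s^{-1}(s\wedge t)^{-\alpha}\eps_n^{\alpha-5\delta}\Big\}.
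\]
The minimum is at most the geometric mean with weights $\frac14$ and $\frac34$, which equals $\Gamma(s,t)\eps_n^{1/80-4\delta}$. The term $\cB^0_sF$ is covered by \eqref{eq.grad1}. Hence $\cB^\infty_sF(u):=\lim_n\cB^n_sF(u)$ exists, and for $0\leq n\leq\infty$,
\begin{equation}\label{eq.B}
\begin{aligned}
\|\chi_t\cB^n_sF\|_\infty&\leq C_K\Gamma(s,t)\|F\|_\infty,\\
\|\chi_t(\cB^n_s-\cB^\infty_s)F\|_\infty&\leq C_K\eps_n^{1/200}\Gamma(s,t)\|F\|_\infty .
\end{aligned}
\end{equation}
Since $\frac78+\frac3{40}=\frac{19}{20}$, we have
\begin{equation}\label{eq.Gamma}
\sup_{s\leq T}\int_0^s\Gamma(s-t,t)^q\,dt<\infty\qquad\text{for }1\leq q<\tfrac{20}{19}.
\end{equation}

\emph{Step 2: The truncated Kolmogorov equation.}
For $0\leq n\leq\infty$ we solve
\begin{equation}\label{eq.H}
H(t)=\chi_t\cB^n_{T-t}F+\int_t^T\chi_t\cB^n_{s-t}H(s)\,ds
\end{equation}
by a Neumann series. By \eqref{eq.B}, its $j$-th term is a Borel function of $(t,u)$ bounded by $\|F\|_\infty h_j(t)$, where
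\[
h_0(t)=C_K\Gamma(T-t,t),\qquad h_{j+1}(t)=C_K\int_t^T\Gamma(s-t,t)h_j(s)\,ds .
\]
By \eqref{eq.Gamma} and H\"older's inequality, $C_K\int_0^se^{-\lambda(s-t)}\Gamma(s-t,t)\,dt\leq\frac12$ for all $s$ if $\lambda$ is large. Then $\int_0^Te^{\lambda t}h_{j+1}\,dt\leq\frac12\int_0^Te^{\lambda t}h_j\,dt$. So $\sum_jh_j$ is integrable, and the series defines a solution $H^n$ of \eqref{eq.H} for almost every $t$. Put
\[
U^n_K(t):=\cP_{T-t}F+\int_t^T\cP_{s-t}H^n(s)\,ds\qquad(0\leq t\leq T).
\]
Comparing the series term by term with the second line of \eqref{eq.B}, we obtain
\begin{equation}\label{eq.Uconv}
\sup_{t\leq T}\|U^n_K(t)-U^\infty_K(t)\|_\infty\leq C_K\eps_n^{1/200}\|F\|_\infty .
\end{equation}

\emph{Step 3: A martingale.}
Let $0\leq n\leq\infty$. Let $v$ be a process which starts at a time $t_0$ and has drift $\chi_t(v(t))f^n(v(t))$ up to a stopping time $\theta\in[t_0,T]$. We claim that
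\begin{equation}\label{eq.Umart}
U^n_K(t\wedge\theta,v(t\wedge\theta)),\quad t_0\leq t\leq T,\quad\text{is a martingale.}
\end{equation}
For $s\in(t_0,T]$ and a bounded Borel function $\Phi$ on $E$, set
\[
Y^{s,\Phi}(t):=\cP_{(s-t)^+}\Phi(v(t\wedge s))-\int_{t_0}^{t\wedge s}\big(\chi_{t'}\cB^n_{s-t'}\Phi\big)(v(t'))\,dt' .
\]
This process is bounded by \eqref{eq.B} and \eqref{eq.Gamma}. If $\Phi$ is an exponential as in \eqref{eq.laplace}, then $Y^{s,\Phi}(\cdot\wedge\theta)$ is a martingale by It\^o's formula. For finite $n$, the expression $\chi_t\cB^n_s\Phi(u)$ is continuous under bounded pointwise convergence of $\Phi$. By \eqref{eq.B}, the same holds for $n=\infty$. The monotone class theorem thus shows that $Y^{s,\Phi}(\cdot\wedge\theta)$ is a martingale for every bounded Borel $\Phi$. By Fubini's theorem and \eqref{eq.H},
\[
Y^{T,F}(t)+\int_{t_0}^TY^{s,H^n(s)}(t)\,ds=U^n_K(t,v(t)).
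\]
All integrals converge absolutely because $\sum_jh_j$ is integrable. This proves \eqref{eq.Umart}.\medskip

\emph{Step 4: A bound which does not depend on $K$.}
For finite $n$, the drift $\chi_tf^n_l$ has a bounded density with respect to $u_l$. The Girsanov theorem gives a process $v$ with this drift from any initial time $t_0$ and state $u$. By \eqref{eq.Umart} with $\theta=T$,
\begin{equation}\label{eq.rep}
U^n_K(t_0,u)=\E F(v(T)).
\end{equation}
Hence $|U^n_K|\leq\|F\|_\infty$. By \eqref{eq.Uconv}, this remains true for $n=\infty$.\medskip

\emph{Step 5: Removal of the truncation.}
Let $u$ be a solution. By Propositions \ref{p.torus} and \ref{p.space}, $N^*(u)<\infty$ almost surely. By \eqref{eq.cauchy} and dominated convergence, $u$ has drift $f^\infty(u)$. Since $N$ is lower semicontinuous,
\[
\theta:=\inf\{t>0:N(t,u(t))>K\}\wedge T
\]
is a stopping time, and Step 3 applies with $n=\infty$. On $\{N^*(u)\leq K\}$ we have $\theta=T$. As $U^\infty_K(T)=F$, Step 4 yields
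\begin{equation}\label{eq.main}
\E\Big|\E\big[F(u(T))\,\big|\,\cF_t\big]-U^\infty_K(t,u(t))\Big|\leq4\|F\|_\infty\,\P(N^*(u)>K).
\end{equation}
The right-hand side tends to zero as $K\to\infty$. The function $U^\infty_K$ does not depend on the solution, and $T$ can be replaced by any earlier time. So \eqref{eq.main} gives the Markov property and, by induction on the number of time points, determines all finite-dimensional distributions of $u$.

Finally, let $F$ be the indicator of a set with $\cP_TF(\xi)=0$. By \eqref{eq.rep} and the Girsanov theorem, $U^n_K(0,\xi)=0$ for all finite $n$. Now \eqref{eq.Uconv} and \eqref{eq.main} show that $\E F(u(T))=0$.
\end{proof}

\begin{rem}
On the torus, the sign of the $c_{lm}$ has played no role in the proof. Theorem \ref{t.uniq} therefore holds there for arbitrary real coefficients, for instance for predator-prey systems. The sign is needed for the global bound in the next section.
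\end{rem}

\section{Existence of solutions}\label{s.ex}

\begin{thm}\label{t.ex}
Assume \textup{(A)}, \textup{(F)} and \textup{(G)}. Then \eqref{eq.rds} has a solution $u$. The approximations $u^n$ converge to $u$ in law on $C([0,T];E)$. For each $t$, the law of $u^n(t)$ converges to that of $u(t)$ in total variation.
\end{thm}

On the torus the approximations contain the growth rate $c_{ll}C_{l,n}$, which tends to infinity. Domination by a super-Brownian motion is then of no use, and we need the following substitute.

\begin{lem}\label{l.global}
Let $\OO=\T^2$. All moments of
\[
\sup_{t\leq T}\,[u^n(t)]+\|f^n(u^n)\|_{L^8(0,T;H^{-1/2})}
\]
are bounded uniformly in $n$.
\end{lem}

\begin{proof}
Write $u=u^n$, $B=f^n(u)$ and $\beta(t):=\|B\|_{L^8(0,t;H^{-1/2})}$. Let $\Xi$ be the larger of the variables in Lemma \ref{l.morrey} and Proposition \ref{p.torus}. We argue pathwise. Lemma \ref{l.morrey} with $R=0$ and $\lambda=C(n+1)$ shows that $[u]$ is bounded. Thus $\beta$ is finite and continuous.

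Let $K(t):=K_0^{\exp(\Lambda t)}$, where $K_0\geq2\Xi^3$ and $\Lambda\geq1$ are chosen below. Suppose that $\beta\leq K$ on some interval $[0,t_*]$, and let $t\leq t_*$. Lemma \ref{l.morrey} with $R=B$ gives $\sup_{s\leq t}[u(s)]\lesssim K(t)$. By \eqref{eq.numinus},
\[
\|\nu^j_{lm}(u(t))\|_-\lesssim\Xi K(t)^2t^{-\alpha}\eps_j^{\alpha-2\delta}\qquad(j\geq1).
\]
We cut the drift at the level $j(t):=\min\{n,\lceil25\log_2K(t)\rceil\}$ and write
\[
B_l(t)=f_l^{j(t)}(u(t))+R_l(t)=h_l(t)u_l(t)+R_l(t).
\]
Since $25(\alpha-2\delta)>2$, we have $\|R(t)\|_-\lesssim\Xi t^{-\alpha}$, which lies in $L^8(0,T)$. Since $c_{lm}\geq0$, we have $h_l(t)\leq a_l+c_{ll}C_{l,j(t)}\leq C\log K(t)$. Moreover, $\int_0^t\log K(s)\,ds\leq\Lambda^{-1}\log K(t)$. A further application of Lemma \ref{l.morrey} improves the bound on $[u]$ to
\[
[u(t)]\lesssim\Xi^3K(t)^{C/\Lambda}.
\]
Fix $\Lambda$ so that the exponent is at most $\frac1{10}$. As $\|h_l(t)\|_\infty\lesssim[u(t)]\eps_{j(t)}^{-\delta}\lesssim[u(t)]K(t)^{1/40}$, we obtain
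\[
\|B(t)\|_-\lesssim[u(t)]^2K(t)^{1/40}+\Xi t^{-\alpha}\lesssim\Xi^6K(t)^{1/2}+\Xi t^{-\alpha}.
\]
Hence $\beta(t_*)\leq C_1\Xi^6K(t_*)^{1/2}$, with $C_1\geq1$ independent of $n$ and $K_0$.

Choose $K_0:=(2C_1\Xi^6)^2$. Then $\beta\leq K$ on $[0,t_*]$ implies $\beta(t_*)\leq K(t_*)/2$. By continuity, $\beta\leq K$ on all of $[0,T]$. Both quantities in the lemma are therefore bounded by a constant times a fixed power of $\Xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ex}]
\emph{Step 1: Tightness.}
The laws of $N^*(u^n)$ are tight. On $\R^d$ this is Proposition \ref{p.space}. On $\T^2$ it follows from Lemma \ref{l.global} and Proposition \ref{p.torus}. Let $\varphi\in C_b^\infty$. On $\{N^*(u^n)\leq K\}$, the drift of $\la u^n_l,\varphi\ra$ is bounded by $C_{K,\varphi}t^{-\alpha}$ because of \eqref{eq.cauchy}, and its quadratic variation has a bounded derivative. So these real processes are tight in $C([0,T])$. Compact containment in $E$ follows from the mass bound on $\T^2$ and from domination on $\R^d$. By Jakubowski's criterion \cite[Section II.4]{Pe}, the sequence $(u^n)$ is tight in $C([0,T];E)$.\medskip

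\emph{Step 2: Identification of limit points.}
Let $u$ be a limit in law of a subsequence. By lower semicontinuity, $N^*(u)<\infty$ almost surely. By \eqref{eq.cauchy}, the limits in Definition \ref{d.sol} exist and $L_{lm}(t)=\int_0^tb^\infty_{lm}(u(s))\,ds$.

On $\R^d$, the measures $b^j_{lm}(u(s))$ are nonnegative and $P_1b^j_{lm}(u(s))$ converges in $L^1$. Hence $b^\infty_{lm}(u(s))$ is a finite measure, whose mass is integrable in $s$ by \eqref{eq.cauchy}. On $\T^2$, the functionals
\[
\sup_t\,[u(t)]\qquad\text{and}\qquad\sup_{t,j}\;t^\alpha\eps_j^{2\delta-\alpha}\|\nu^j_{lm}(u(t))\|_-
\]
are lower semicontinuous. They are tight along $(u^n)$ by Lemma \ref{l.global} and \eqref{eq.numinus}, hence finite for $u$. Thus $b^\infty_{lm}(u)\in L^8(0,T;H^{-1/2})$. This verifies part (1) of the definition.

For fixed $j$, the map $u\mapsto\int_0^\cdot\la b^j_{lm}(u(s)),\varphi\ra\,ds$ is continuous on path space. By \eqref{eq.cauchy},
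\[
\int_0^T\big|\la b^n_{lm}(u^n)-b^j_{lm}(u^n),\varphi\ra\big|\,ds\leq C_\varphi N^*(u^n)\,\eps_j^{\alpha-5\delta}\qquad(n\geq j).
\]
Letting first $n$ and then $j$ tend to infinity, we see that the local martingales \eqref{eq.mp} for $u^n$ converge in law, jointly with $u^n$ and with their covariations, to the corresponding expressions for $u$. Limits in law of continuous local martingales are local martingales. Applied to the $M_l$ and to their compensated products, this verifies part (2).

So $u$ is a solution. By Theorem \ref{t.uniq}, the whole sequence converges.\medskip

\emph{Step 3: Total variation.}
The proof of \eqref{eq.main} applies to $u^n$ with $U^n_K$ in place of $U^\infty_K$. Together with \eqref{eq.Uconv}, it gives for $\|F\|_\infty\leq1$
\[
|\E F(u^n(T))-\E F(u(T))|\leq4\P(N^*(u^n)>K)+4\P(N^*(u)>K)+C_K\eps_n^{1/200}.
\]
Take the supremum over $F$, let $n\to\infty$ and then $K\to\infty$. Earlier times are treated in the same way.
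\end{proof}

By uniqueness, the laws obtained for different $T$ are consistent. They define a solution on $[0,\infty)$.

\section{Two examples}\label{s.examples}

We first take $r=1$, which is the equation of \cite{MT} in two space dimensions.

\begin{thm}
Let $\kappa,c,\gamma>0$, $a\in\R$ and $0\leq\xi\in L^\infty(\T^2)$. As $\eps=2^{-n}\to0$, the solutions of
\[
du=\Big[\kappa\Delta u+\Big(a+\frac{c\gamma}{2\kappa}\int_\eps^1p_v(0)\,dv\Big)u-c\,u\,P_\eps u\Big]dt+\sqrt{\gamma u}\,dW,\qquad u(0)=\xi,
\]
converge in law to a continuous measure-valued Markov process. It is the unique solution, in the sense of Definition \ref{d.sol}, of the renormalized Fisher--KPP equation with branching noise on $\T^2$. For each $t>0$, the measure $u(t)$ is almost surely singular with respect to Lebesgue measure.
\end{thm}

\begin{proof}
Apply Theorems \ref{t.uniq} and \ref{t.ex}. The free process on $\T^2$ is the projection of planar super-Brownian motion, which is singular at time $t$ \cite{DH}. Absolute continuity of the laws transfers this property to $u(t)$.
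\end{proof}

Our second example is the competing species model of \cite{EP1}. There the collision local time $L$ of $u_1$ and $u_2$ is the limit in probability, as $\eps\to0$, of
\[
\int_0^t\iint p_\eps(x-y)\,\varphi\Big(\frac{x+y}2\Big)u_1(s,dx)\,u_2(s,dy)\,ds .
\]
Since $|z|p_\eps(z)\lesssim\sqrt\eps\,p_{2\eps}(z)$, replacing $\varphi(\frac{x+y}2)$ by $\varphi(x)$ or $\varphi(y)$ does not change the limit. Hence every solution in the sense of \cite{EP1} satisfies Definition \ref{d.sol} with $L_{12}=L_{21}=L$, and Theorem \ref{t.uniq} gives the following.

\begin{thm}
Let $d\in\{2,3\}$ and $\lambda_1,\lambda_2\geq0$, and let $\xi_1,\xi_2$ be nonnegative bounded functions on $\R^d$ with compact support. Then the solution of the martingale problem
\[
du_l=\tfrac12\Delta u_l\,dt-\lambda_l\,dL+\sqrt{u_l}\,dW_l,\qquad u_l(0)=\xi_l,\qquad l=1,2,
\]
is unique in law. At each fixed time, its law is absolutely continuous with respect to that of two independent super-Brownian motions started in $\xi_1$ and $\xi_2$.
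\end{thm}

\begin{thebibliography}{99}

\bibitem{ABBP} S. R. Athreya, M. T. Barlow, R. F. Bass and E. A. Perkins, \emph{Degenerate stochastic differential equations and super-Markov chains}, Probab. Theory Related Fields 123 (2002).

\bibitem{BEP} M. T. Barlow, S. N. Evans and E. A. Perkins, \emph{Collision local times and measure-valued processes}, Canad. J. Math. 43 (1991).

\bibitem{BP} R. F. Bass and E. A. Perkins, \emph{Degenerate stochastic differential equations with H\"older continuous coefficients and super-Markov chains}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{CS} J. L. Cardy and R. L. Sugar, \emph{Directed percolation and Reggeon field theory}, J. Phys. A 13 (1980).

\bibitem{DD} G. Da Prato and A. Debussche, \emph{Strong solutions to the stochastic quantization equations}, Ann. Probab. 31 (2003).

\bibitem{Da} D. A. Dawson, \emph{Geostochastic calculus}, Canad. J. Statist. 6 (1978).

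\bibitem{DH} D. A. Dawson and K. J. Hochberg, \emph{The carrying dimension of a stochastic measure diffusion}, Ann. Probab. 7 (1979).

\bibitem{DIP} D. A. Dawson, I. Iscoe and E. A. Perkins, \emph{Super-Brownian motion: path properties and hitting probabilities}, Probab. Theory Related Fields 83 (1989).

\bibitem{DMP} R. Durrett, L. Mytnik and E. Perkins, \emph{Competing super-Brownian motions as limits of interacting particle systems}, Electron. J. Probab. 10 (2005).

\bibitem{EP1} S. N. Evans and E. A. Perkins, \emph{Measure-valued branching diffusions with singular interactions}, Canad. J. Math. 46 (1994).

\bibitem{EP2} S. N. Evans and E. A. Perkins, \emph{Collision local times, historical stochastic calculus, and competing superprocesses}, Electron. J. Probab. 3 (1998).

\bibitem{HR} M. Hairer and T. Rosati, \emph{Global existence for perturbations of the 2D stochastic Navier--Stokes equations with space-time white noise}, Ann. PDE 10 (2024).

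\bibitem{Ja} H. K. Janssen, \emph{On the nonequilibrium phase transition in reaction-diffusion systems with an absorbing stationary state}, Z. Phys. B 42 (1981).

\bibitem{Ku} M. C. Kunze, \emph{Stochastic reaction-diffusion systems with H\"older continuous multiplicative noise}, arXiv:1209.4821.

\bibitem{LXY} P.-S. Li, J. Xiong and X. Yang, \emph{Pathwise uniqueness for the stochastic heat equation with a $3/4$-H\"older diffusion coefficient}, arXiv:2611.26544.

\bibitem{MRS} J. C. Mattingly, M. Romito and L. Su, \emph{The Gaussian structure of the singular stochastic Burgers equation}, Forum Math. Sigma 10 (2022).

\bibitem{MT} C. Mueller and R. Tribe, \emph{Stochastic p.d.e.'s arising from the long range contact and long range voter processes}, Probab. Theory Related Fields 102 (1995).

\bibitem{My} L. Mytnik, \emph{Uniqueness for a competing species model}, Canad. J. Math. 51 (1999).

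\bibitem{MP} L. Mytnik and E. Perkins, \emph{Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case}, Probab. Theory Related Fields 149 (2011).

\bibitem{SBM} \emph{Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion}, preprint, arXiv:2612.17220.

\bibitem{Pe} E. Perkins, \emph{Dawson--Watanabe superprocesses and measure-valued diffusions}, Lectures on Probability Theory and Statistics (Saint-Flour, 1999), Lecture Notes in Math. 1781, Springer, 2002.

\bibitem{Ro} J. Rosen, \emph{Renormalization and limit theorems for self-intersections of superprocesses}, Ann. Probab. 20 (1992).

\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.

\end{thebibliography}

\end{document}
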